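\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
{\theoremstyle{remark}\newtheorem{rem}{Remark}[section]}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cT}{\mathcal T}

\title{\bf Free energy and spontaneous sublattice order of the hard hexagon model from finite-size form factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Baxter's formulas for the free energy and the order parameter of the hard hexagon model, and show that sublattice order sets in exactly at the activity $(11+5\sqrt5)/2$. The order parameter comes from a determinant formula for a form factor between quasi-degenerate eigenstates of the transfer matrix.
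\end{abstract}

\section{Introduction}

Levy-Bencheton and Terras \cite{LT} computed the order parameter of the cyclic solid-on-solid (SOS) model by a method going back to \cite{Bax73,IKMT}. The order parameter is identified with a form factor between quasi-degenerate eigenstates. This form factor is a determinant in finite volume, and a Fourier transform turns the determinant into an infinite product. Our purpose is to use this idea to prove Baxter's solution of the hard hexagon model.

The model lives on the triangular lattice, drawn as $\Z^2$ with edges in the directions $(1,0)$, $(0,1)$, $(1,1)$. Each site $j$ has an occupation number $\sigma_j\in\{0,1\}$, neighbouring sites are never both occupied, and each particle has weight $z>0$. The three sublattices are labelled by $j_1+j_2$ modulo $3$. The activity is parametrized by $-1<p<1$ through
\begin{equation}\label{z}
 z=\Big(\frac{\theta(2\la)}{\theta(\la)}\Big)^5,\qquad \la=\frac\pi5,\qquad
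 \theta(u)=\sin u\prod_{n\ge1}(1-2p^n\cos2u+p^{2n}).
\end{equation}
It increases from $0$ to $\infty$, and $p=0$ gives $z_c=(11+5\sqrt5)/2$.

In 1980 Baxter \cite{Bax80,Bax82} found the partition function per site. With $s=\operatorname{sgn}(p)|p|^{5/3}$, his result can be written as
\begin{equation}\label{kappa}
 \kappa=\frac{3\sqrt3}{10}\,\frac{\theta'(0)\,\theta(2\la)^2}{\theta(\la)^3}
 \prod_{n\ge1}\Big[\frac{1+s^n+s^{2n}}{(1-s^n)^2}\Big]^{(\operatorname{sgn}p)^n}.
\end{equation}
He also found that the system is disordered for $z<z_c$, while for $z>z_c$ the density of one sublattice exceeds that of the others by
\begin{equation}\label{R}
 R=\prod_{n\ge1}\frac{(1-x^n)(1-x^{5n})}{(1-x^{3n})^2},\qquad x=\exp\frac{4\pi^2}{5\log p}.
\end{equation}

The $q$-series identities in this derivation are theorems \cite{And}. However, the derivation assumes that the corner transfer matrices have infinite-volume limits with certain analyticity and periodicity properties. The later treatments by row transfer matrices \cite{BP,KP} start from an exact functional equation, and assume that the leading eigenvalues have no zeros in certain strips. Rigorous methods give uniqueness of the Gibbs measure at small $z$ (for instance $z<5^5/4^6$ \cite{Wei}) and sublattice order at large $z$ (see \cite{JL}). Baxter's formulas for the $F$-model and for the random-cluster model with $q>4$ are the subject of the recent work \cite{FK}. For hard hexagons, to our knowledge, neither the value of $z_c$ nor the validity of \eqref{kappa} and \eqref{R} up to $z_c$ has been proved.

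We prove the following statements, without any assumption.
\begin{itemize}
\item Formula \eqref{kappa} holds for every $z>0$.
\item For $z<z_c$, correlations on the torus decay exponentially, and no Gibbs measure has sublattice order.
\item For $z>z_c$, correlations on the torus have long-range order of amplitude $2R^2/9$. There are three Gibbs measures with density $\rho+2R/3$ on one sublattice and $\rho-R/3$ on the others, where $\rho=z\,\partial_z\log\kappa$.
\end{itemize}

In Section~\ref{s2} we derive a determinant formula for the form factor of $\sigma_0$. In Section~\ref{s3} we show that the functional equation forces a spectral gap, with one or three leading eigenvalues. In Section~\ref{s4} we evaluate the form factor between leading states, and in Section~\ref{s5} we deduce the results above. Two appendices contain estimates on theta functions and an algebraic lemma.

\section{The form factor in finite volume}\label{s2}

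Let $p\neq0$ and write $|p|=e^{-2T}$. The zeros of $\theta$ form a lattice $\Gamma$, generated by $\pi$ and $iT$ if $p>0$, and by $\pi$ and $\pi/2+iT$ if $p<0$. A face with occupation numbers $a,b,c,d$, read anticlockwise from the lower left corner, has Baxter's weight $W(abcd|u)$ \cite[Ch.~14]{Bax82}. Its non-zero values are
\begin{gather*}
 W(0000)=w_1=\frac{\theta(3\la-u)}{\theta(3\la)},\qquad
 W(1000)=W(0010)=w_2=\frac{\theta(\la-u)}{\theta(\la)},\\
 W(0100)=W(0001)=w_3=\frac{\theta(u)}{\sqrt{\theta(\la)\theta(2\la)}},\\
 W(1010)=w_4=\frac{\theta(4\la-u)}{\theta(4\la)},\qquad
 W(0101)=w_5=\frac{\theta(2\la-u)}{\theta(2\la)}.
\end{gather*}
On a ring of $N$ sites, with purely imaginary inhomogeneities $\xi_1,\dots,\xi_N$, the transfer matrix is
\[
 V(u)_{a,a'}=\prod_{k=1}^NW(a_{k-1}a_ka'_ka'_{k-1}|u-\xi_k).
\]
It is indexed by configurations without adjacent particles. For $\xi=0$ the matrix $w_1(-\la)^{-N}V(-\la)$ is conjugate, by a diagonal matrix of signs, to the hard hexagon transfer matrix $\cT$. The entries of $\cT$ are $z^{(|a|+|a'|)/2}$ for compatible rows and $0$ otherwise.

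It is convenient to normalize $V$ as
\[
 \hat t(v)=V(v-2\la)\prod_{k=1}^N\mathsf n(v-\xi_k),\qquad
 \mathsf n(v)=\frac{\theta(\la)\theta(v)}{\theta(\la+v)\theta(\la-v)} .
\]
These matrices commute, and they satisfy the Baxter--Pearce identity \cite{BP}
\begin{equation}\label{pent}
 \hat t(v+2\la)\,\hat t(v-2\la)=1+\hat t(v).
\end{equation}
This is a finite-size fusion identity (see also \cite{BR}). It comes from triangularizing a column of two faces in a basis independent of $u$, so it holds for all $\xi$. We also have
\begin{equation}\label{sym}
 \hat t(v)^*=\hat t(-\bar v),\qquad \hat t(v+\gamma)=\hat t(v)\quad(\gamma\in\Gamma).
\end{equation}
Indeed, $u\to\la-u$ exchanges the diagonals of a face, and $v\to v+\gamma$ preserves $\mathsf nW$, in both cases up to a factor $g^{a+c-b-d}$ that cancels along a row. For the same reason, adding a period to one $\xi_k$ only conjugates $\hat t$. By \eqref{sym} there is an orthonormal basis of joint eigenvectors $\ket t$, with eigenvalues $t(v)$. Since $W(abcd|0)$ forces $b=d$, we have $\sigma_kV(\xi_k)=V(\xi_k)\sigma_{k-1}$, that is,
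\begin{equation}\label{shift}
 \bra t\sigma_k\ket{t'}=\frac{t(\xi_k+2\la)}{t'(\xi_k+2\la)}\,\bra t\sigma_{k-1}\ket{t'} .
\end{equation}

Now let $p>0$, let the number of sites be an odd integer $M\ge3$, and let the $\xi_k$ be distinct modulo $\Gamma$. Let $g_1,\dots,g_M$ be a basis of the space $\mathcal L$ of $\Gamma$-elliptic functions that vanish at the $\xi_k$ and have at most simple poles at the $\xi_k\pm\la$. Set $\zeta=e^{2i\la}$ and
\begin{equation}\label{D}
 D_\tau(t,t')=\det_{j,k}\big[g_j(\xi_k+2\la)+\tau\,t(\xi_k+2\la)\,t'(\xi_k+2\la)\,g_j(\xi_k+3\la)\big].
\end{equation}

\begin{prop}\label{p-det}
Let $t\ne t'$ be simple eigenvalues with $D_1(t,t)D_1(t',t')\ne0$. Then
\begin{equation}\label{ff}
 5\,|\bra t\sigma_0\ket{t'}|^2=
 \frac{\big[e^{-iM\la}D_\zeta(t,t')+e^{iM\la}D_{1/\zeta}(t,t')\big]^2}{D_1(t,t)\,D_1(t',t')}.
\end{equation}
\end{prop}

The proof deforms the model into the antiperiodic SOS model. That model was solved by separation of variables in \cite{FS,Nic}, and its form factors were found in \cite{LNT}. We rederive what we need in a basis generated by the transfer matrix, as in \cite{MN}. The return to hard hexagons is a singular limit, treated in Appendix~\ref{aB}.

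\begin{proof}
\emph{The SOS model.} Let $\eta$ be real and close to $\la$. A path is a sequence $(H_j)$ with $H_j-H_{j-1}=e_j\eta$, $e_j=\pm1$, and $H_{j+M}=\pi-H_j$. There are $2^M$ paths. Assume for now that $\theta(H_j)\neq0$ on all of them. A face with heights $a,b,c,d$ and $b=a+e\eta$ has weight
\begin{equation}\label{sos}
 \frac{\theta(\eta-u)}{\theta(\eta)}\ \ (a\ne c),\qquad
 \frac{\theta(a+eu)}{\theta(a)}\ \ (a=c,\ b=d),\qquad
 -\frac{\theta(u)\theta(b)}{\theta(\eta)\theta(a)}\ \ (b\ne d).
\end{equation}
The corresponding transfer matrices, still written $V(u)$, commute and satisfy the standard quantum determinant relation (see \cite{FS,Nic})
\begin{equation}\label{qdet}
 V(\xi_k)V(\xi_k+\eta)=\prod_{j}\frac{\theta(\eta+\xi_k-\xi_j)\,\theta(\eta-\xi_k+\xi_j)}{\theta(\eta)^2}.
\end{equation}

Let $\Theta_l$ be the $M$-dimensional span of the products $\prod_k\theta(u-u_k)$ with $\sum u_k=\sum\xi_k+M\eta/2-\pi/2-l$. In a row with lower path $H$ and upper path $H_k+\nu_k\eta$, the weight of face $k$ is a multiple of $\theta(u-\xi_k-\frac12(\eta+\nu_kH_k-\nu_{k-1}H_{k-1}))$. Since $\nu_M=-\nu_0$, all entries of $V$ lie in $\Theta_0$.

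For $I\subset\{1,\dots,M\}$ put $\xi_k^I=\xi_k+\eta1_{k\in I}$ and $H^I=\pi/2+(|I|-M/2)\eta$. For a basis $(\vartheta_j)$ of $\Theta_l$, Frobenius' formula reads
\begin{equation}\label{frob}
 \det\vartheta_j(\xi_k^I)=C_l\,\theta(H^I+l)\prod_{j<k}\theta(\xi^I_j-\xi^I_k),\qquad C_l\ne0 .
\end{equation}

\emph{A basis.} Let $\bra\emptyset$ be evaluation at the path with $e_1=\dots=e_M=1$, and let $\bra I=\bra\emptyset\prod_{k\in I}V(\xi_k)$. Apply the factors in decreasing order of $k$. By induction, when $V(\xi_k)$ is applied, every path present begins with $k$ up steps. Above an up step, the pair $(\nu_{j-1},\nu_j)$ is $(+,+)$, $(+,-)$ or $(-,-)$, and the last choice has weight zero for $j=k$. Hence $\nu_0=\dots=\nu_{k-1}=+$. The lowest new path has $\nu_j=-$ for $j\ge k$. It has step $k$ reversed, and its weight is non-zero.

So $\bra I$ is supported on paths with $H_0=H^I$, and the lowest of these has its down steps exactly at $I$. By triangularity, the $\bra I$ form a basis.

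\emph{Eigenvectors.} Let $\Lambda\in\Theta_0$ solve the scalar equations \eqref{qdet}, and define $\ket\Lambda$ by $\langle I|\Lambda\rangle=\prod_{k\in I}\Lambda(\xi_k)$. The function $\bra I(V(u)-\Lambda(u))\ket\Lambda$ belongs to $\Theta_0$ and vanishes at all the $\xi_k^I$, so it is zero by \eqref{frob}. Thus $\ket\Lambda$ is an eigenvector, and it spans its eigenspace.

For a basis $(\vartheta_j)$ of $\Theta_0$, consider the operator
\[
 \Pi_\Lambda=\det_{j,k}\big[\Lambda(\xi_k+\eta)\vartheta_j(\xi_k)+V(\xi_k)\vartheta_j(\xi_k+\eta)\big].
\]
By \eqref{qdet}, the matrix in brackets annihilates the vector of coefficients of $V-\Lambda$ in this basis. Cramer's rule gives $(V(u)-\Lambda(u))\Pi_\Lambda=0$, so $\Pi_\Lambda=\ket\Lambda\bra\emptyset\Pi_\Lambda$. For a function $A$ of $H_0$ we obtain
\begin{equation}\label{word}
 \Pi_\Lambda A\,\Pi_{\Lambda'}A\,\Pi_\Lambda=Z_A(\Lambda,\Lambda')\,Z_A(\Lambda',\Lambda)\,\Pi_\Lambda ,
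\end{equation}
where
\begin{equation}\label{Z}
 Z_A(\Lambda,\Lambda')=\bra\emptyset\Pi_\Lambda A\ket{\Lambda'}
 =\sum_IA(H^I)\det\vartheta_j(\xi^I_k)\prod_{k\notin I}\Lambda(\xi_k+\eta)\prod_{k\in I}\Lambda'(\xi_k).
\end{equation}

\emph{Restriction.} At $\eta=\la$, keep only the heights $\la,2\la,3\la,4\la$, and call $\la$ and $4\la$ occupied, as in \cite{ABF}. On functions that are even under $H\to\pi-H$, the restricted transfer matrix is the one built from $W$, conjugated by $\prod_j(-1)^{\sigma_j}\theta(H_j)^{1/2}$.

The unnormalized eigenvalues $\Lambda,\Lambda'$ corresponding to $t,t'$ solve \eqref{qdet} at $\eta=\la$. The Jacobians of this system at these solutions are non-zero multiples of $D_1(t,t)$ and $D_1(t',t')$. Hence both solutions extend smoothly in $\eta$, and Proposition~\ref{p-res} shows that \eqref{word} holds in the restricted model. There $\Pi_\Lambda=Z_1(\Lambda,\Lambda)\ket t\bra t$ on even functions, after the conjugation.

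Take $A=\cos2H_0=\cos4\la+\frac{\sqrt5}2\sigma_0$. By multilinearity, the sums \eqref{Z} for $1$ and for $e^{\pm2iH_0}$ are $D_1$ and $-e^{\mp iM\la}D_{\zeta^{\pm1}}$, up to a common factor independent of $\Lambda'$. This factor cancels, and \eqref{ff} follows.
\end{proof}

\begin{rem}\label{r3}
For $M=3$ and $\eta=\la$ every path is restricted, so the construction applies without deformation. Any $t\in\mathcal L$ solving \eqref{pent} therefore gives a simple SOS eigenvalue. Its eigenvector is even. Otherwise $-t$ would have an even eigenvector and would also solve \eqref{pent}, which is impossible. So $t$ is an eigenvalue of the three-site matrix $\hat t$.
\end{rem}

\section{The leading eigenvalues in the thermodynamic limit}\label{s3}

We return to general $p\ne0$ and $N$. Fix $T_0$ and assume $T\le T_0$. The positive constants $c,C$ may change from line to line and depend only on $T_0$. We write $\eps_N=e^{-cN/T}$ and $\omega=e^{2\pi i/3}$. Consider the strips
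\[
 S=\{\la/2\le\Re v\le2\la\},\qquad S_*=\{\la\le\Re v\le3\la/2\}.
\]
The Green function of $S$ and its periodization are
\[
 G(v,a)=\log\Big|\frac{\sin\frac53(v+\bar a-\la)}{\sin\frac53(v-a)}\Big|,\qquad
 G_T(v,a)=\sum_{n\in\Z}G(v,a+2inT).
\]
The poles of $\mathsf n$ in $S$ form the set $P=\la+iT\Z$ if $p>0$, and $P=\{\la,\,3\la/2+iT\}+2iT\Z$ if $p<0$. Let $b$ be a meromorphic function with $\log|b|=\sum_{a\in P}G(\cdot,a)$, and let $B(v)=\prod_kb(v-\xi_k)$. For an eigenvalue $t$, put
\[
 f=t/B,\qquad \|t\|_*=\max_{S_*}|f| .
\]
Then $f$ is holomorphic in $S$, and $|f|$ has period $2iT$. For $\xi=0$, comparing the poles at $v=\la$ shows that the corresponding eigenvalue of $\cT$ has modulus
\begin{equation}\label{Tf}
 |f(\la)|\,\kappa^N,
\end{equation}
with $\kappa$ defined by \eqref{kappa}. The product in \eqref{kappa} is $\exp\sum_{a\in P\setminus\{\la\}}G(\la,a)$.

\begin{prop}\label{p-level}
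Let $E>0$ and $N\ge N_0(E,T_0)$. If $\|t\|_*\ge e^{-E/T}$, then
\begin{equation}\label{level}
 \log|f(v)|=-\sum_{i=1}^rG_T(v,v_i)+O(\eps_N),\qquad \la/2\le\Re v\le9\la/4,
\end{equation}
where $r\le C(E+1)$ and $7\la/8\le\Re v_i\le13\la/8$.
\end{prop}

\begin{proof}
By \eqref{pent} and \eqref{sym},
\begin{equation}\label{line}
 |t(v\pm2\la)|^2=1+t(v)\qquad\text{for }\Re v\in\tfrac\pi2\Z .
\end{equation}
The function $t$ has no pole within distance $\la/2$ of these lines. The boundary of this region consists precisely of the lines shifted by $\pm2\la$. So the maximum $\mu$ of $|t|$ in the region satisfies $\mu^2\le1+\mu$. In particular $|f|\le2$ on $\partial S$, and hence in $S$.

The function $\log(2/|f|)$ is non-negative and superharmonic in $S$, and it is at most $C(E+1)/T$ at some point of $S_*$. It dominates the sum of $G_T(\cdot,a)$ over the zeros $a$ of $f$ in a period. By \eqref{green}, there are at most $C(E+1)$ such zeros with $3\la/4\le\Re a\le7\la/4$. Subtract their Green functions and apply Harnack's inequality. We find $d\in(3\la/8,7\la/16)$ such that
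\[
 |f|\ge e^{-C(E)/T}\quad\text{on the lines }\Re v=\la+d\text{ and }\Re v=3\la/2-d .
\]

Let $g=\log|B|$, so that $g\ge cN/T$ on $S_*$. The function $g(v)-g(3\la-\bar v)$ is harmonic inside $S_*$. It vanishes on the right side of $S_*$ and equals $g$ on the left side. It is therefore at least $cN/T$ on $\Re v=\la+d$. Likewise $g(v)-g(2\la-\bar v)\ge cN/T$ on $\Re v=3\la/2-d$. For real $y$, \eqref{pent} and \eqref{sym} give
\[
 |t(d+iy)|\le\frac{1+|t(2\la-d+iy)|}{|t(\la+d+iy)|},\qquad
 |t(\tfrac\pi2-d+iy)|\le\frac{1+|t(\frac\la2+d+iy)|}{|t(\frac{3\la}2-d+iy)|}.
\]
Both bounds are at most $\eps_N$ for large $N$. By \eqref{sym} and the maximum principle,
\begin{equation}\label{small}
 |t(v)|\le\eps_N\qquad\text{if }\operatorname{dist}(\Re v,\tfrac\pi2\Z)\le3\la/8 .
\end{equation}

Now \eqref{line} gives $|f|=1+O(\eps_N)$ on $\partial S$. This proves \eqref{level} in $S$, the $v_i$ being the zeros of $f$ in a period. By \eqref{pent}, a zero with $\Re v_i>13\la/8$ would force $t(v_i-2\la)=-1$, and one with $\Re v_i<7\la/8$ would force $t(v_i+2\la)=-1$. Both contradict \eqref{small}.

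Finally, $|t(v)\,t(4\la-\bar v)|=|1+t(v-2\la)|=1+O(\eps_N)$ for $|\Re v-2\la|\le\la/4$. Since $G$ is odd under $v\to4\la-\bar v$, this extends \eqref{level} to $\Re v\le9\la/4$.
\end{proof}

We say that an eigenvalue satisfying \eqref{level} has \emph{level} $r$. Eigenvalues are always counted with multiplicity.

\begin{prop}\label{p-gap}
Let $N$ be large, and divisible by $3$ if $p>0$.
\begin{enumerate}
\item[(i)] If $p<0$, exactly one eigenvalue $t_0$ has level zero. If $p>0$, exactly three do. They can be labelled $t_a$, $a\in\Z/3\Z$, so that $t_a/t_0=\omega^a+O(\eps_N)$ for $3\la/4\le\Re v\le2\la$.
\item[(ii)] All other eigenvalues satisfy $\|t\|_*\le e^{-c/T}$.
\item[(iii)] For $N\ge N_0(E,T_0)$, at most $N^{C(E+1)}$ eigenvalues satisfy $\|t\|_*\ge e^{-E/T}$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (ii) follows from Proposition~\ref{p-level} with $E=1$ and \eqref{green}.

An eigenvalue of level $r$ has $\|t\|_*\ge e^{-C(r+1)/T}$ by \eqref{mean}. For $N\ge N_0(r,T_0)$, Proposition~\ref{p-level} thus applies to all nearby eigenvalues. As $f$ has no zero on $\partial S$, having level $r$ is an open and closed condition along continuous families of eigenvalues. For each sign of $p$, the number of eigenvalues of level $r$ is therefore independent of $\xi$ and of $T\le T_0$. We compute it at $\xi=0$ as $T\to0$ with $N$ fixed, using \eqref{Tf} and \eqref{zk}.

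If $p<0$, then $z\to0$. One eigenvalue of $\cT$ tends to $1$, and the others are $O(z^{1/2})$. If $p>0$, then $z\to\infty$, and $z^{-N/3}\cT$ is a cyclic permutation of the three close-packed rows up to $O(z^{-1/2})$. So $T\log|f(\la)|\to0$ for one, respectively three, eigenvalues, and $f(\la)\to0$ for the others. With (ii), this gives the counts in (i).

The ratio of two level-zero eigenvalues has modulus $1+O(\eps_N)$ by \eqref{level}. Hence it equals $\alpha+O(\eps_N)$ for $3\la/4\le\Re v\le2\la$, with $|\alpha|=1$. Both eigenvalues satisfy
\[
 t(3\la/4)\,t(7\la/4)=1+\overline{t(5\la/4)},\qquad |t(5\la/4)|\ge1/\eps_N .
\]
So $\alpha^3=1+O(\eps_N)$. By continuity, the cube roots that occur are those seen as $T\to0$, namely $1,\omega,\omega^2$.

For (iii), consider the real symmetric matrix $\mathsf h=(T/\la)V'(0)V(0)^{-1}$. Differentiating \eqref{level} at $v=2\la$ shows that its eigenvalues at level $r$ and at level zero differ by at most $C(r+1)$. By \eqref{trop}, as $T\to0$ it tends to the diagonal matrix $\sum_kh(\sigma_{k-1}\sigma_k\sigma_{k+1})$, with $h$ given by
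\[
\begin{array}{c|cccc}
 &000&100,\ 001&101&010\\\hline
 p<0&-3/2&-1/2&1/2&3/2\\
 p>0&1&-3&3&-1
\end{array}
\]
For $p<0$, the energy above the minimum is $5$ per particle. For $p>0$, consecutive particles at distance $k$ contribute $20/3$ if $k=2$ and $10(k-3)/3$ if $k\ge3$. The level-zero states tend to minimizers. At most $N^{C(r+1)}$ configurations lie within $C(r+1)$ of the minimum, which proves (iii).
\end{proof}

There are at most $2^N$ eigenvalues. Taking $E$ large in (iii), we obtain for large $N$
\begin{equation}\label{tail}
 \sum_{t\text{ not of level }0}\|t\|_*^{\,N/4}\le\eps_N .
\end{equation}

\section{The thermodynamic limit of the form factor}\label{s4}

In this section $p>0$. From now on constants may depend on $p$, and all estimates are locally uniform in $p\ne0$. We first choose inhomogeneities for which the Fourier transform block-diagonalizes the matrix in \eqref{D}.

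\begin{prop}\label{p-eq}
Let $M=3m$ with $m$ odd, and let $\xi_k=ikT/M$. For $a\ne b$,
\[
 |\bra{t_a}\sigma_0\ket{t_b}|=R/3+O(e^{-cM}).
\]
\end{prop}

\begin{proof}
Translation of $v$ by $iT/M$ permutes the $\xi_k$ cyclically modulo $\Gamma$. It therefore permutes the $t_a$. It does so cyclically, because it preserves their ratios. So each $t_a$ has period $iT'$, where $T'=T/m$.

By Remark~\ref{r3}, $t_a$ is then also an eigenvalue of the three-site model with parameters $T',\xi_1,\xi_2,\xi_3$. Let $\tilde\theta$ be the theta function of that model, and let $\tilde\sigma_{ab}$ be its matrix elements of $\sigma_0$.

By \eqref{shift}, $\tilde\sigma_{aa}=(1-|\psi|^2)/3$, where $\psi$ is the component of the eigenvector on the empty row. By \eqref{trop}, the entries in that row of the three-site matrix $\hat t(5\la/4)$ are at most $\exp\{(\frac52\la^2+o(1))/T'\}$ in modulus. By \eqref{mean}, $|t_a(5\la/4)|=\exp\{(\frac{15}2\la^2+o(1))/T'\}$. Hence
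\begin{equation}\label{third}
 \tilde\sigma_{aa}=1/3+O(e^{-cm}).
\end{equation}

The matrix in \eqref{D} represents a map $\mathcal L\to\mathbb C^M$ that intertwines translation by $iT'$ with the shift $k\to k+3$. It splits into $m$ blocks of size three. The eigenspaces of the translation are the normalized three-site spaces $\Theta_l$, with $l=\pi j/m$ and $|j|<m/2$. By \eqref{frob}, the determinant of a block is proportional to
\[
 \sum_{n=0}^3\tau^n\,\tilde\theta\big((n+1)\la+l\big)\,d_n .
\]
Here $d_n$ collects the terms with $|I|=n$ and does not depend on $l$. Moreover $d_0$ is non-zero and does not depend on $a,b$.

The covector $\bra\emptyset\Pi_\Lambda$ is a left eigenvector. So by \eqref{Z}, $\tilde\theta((n+1)\la)\,d_n$ is proportional to the three-site matrix element of $1_{H_0=(n+1)\la}$ between the states $a$ and $b$. These states are even, so the four numbers are in the ratios
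\[
 (\beta_0,\beta_1,\beta_2,\beta_3)=(1,\beta,\beta,1),\qquad \beta=\delta_{ab}/\tilde\sigma_{ab}-1 .
\]
Thus $\beta=-1$ for $a\ne b$, and $\beta=2+O(e^{-cm})$ for $a=b$ by \eqref{third}.

Apply Jacobi's transformation \eqref{jac}, and put $X=x^m$. For $\tau^5=1$ we get, up to a non-zero factor independent of $\tau,a,b$,
\[
 D_\tau(t_a,t_b)=\prod_{|j|<m/2}\Phi_\beta(\tau x^j),\qquad
 \Phi_\beta(y)=\sum_{n=0}^3\beta_n\,y^n\,\frac{J(X^{n+1}y^5;X^5)}{J(X^{n+1};X^5)} .
\]
Since $\Phi_\beta(1/y)=y^{-3}\Phi_\beta(y)$, the two terms in the numerator of \eqref{ff} are equal, and the factors $j$ and $-j$ can be paired. For $X^{1/2}\le|y|\le1$, the series of $J$ gives
\[
 \Phi_\beta(y)=(1+\beta y+\beta y^2+y^3)(1-Xy^{-2})+O(X^{1/2}).
\]
The cubic is $(1-y)(1-y^2)$ for $\beta=-1$, and $(1+y)(1+y+y^2)$ for $\beta=2$. All the factors that occur are bounded away from zero, so $D_1(t_a,t_a)\ne0$ and Proposition~\ref{p-det} applies. As $m-2j$ runs over odd integers, we find up to $O(e^{-cm})$
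\[
 \frac{\sqrt5}2|\bra{t_a}\sigma_0\ket{t_b}|=\frac{|1-\zeta||1-\zeta^2|}6
 \prod_{n\ge1}\left|\frac{(1-\zeta x^n)(1-\zeta^2x^{2n})(1-\zeta^2x^{2n-1})}{(1+x^n)(1+x^n+x^{2n})(1-x^{2n-1})}\right|^2 .
\]
Now use $\prod(1+x^n)(1-x^{2n-1})=1$, and $|1-\zeta y|^2|1-\zeta^2y|^2=(1-y^5)/(1-y)$ for real $y$. The right-hand side becomes $\sqrt5R/6$.
\end{proof}

We remove the inhomogeneities by exchanging rows and columns. This is a finite-size form of Baxter's $Z$-invariance \cite{Bax78}.

\begin{prop}\label{p-hom}
For $\xi=0$ and $3\mid N$,
\[
 \sum_a|\bra{t_a}\sigma_0\ket{t_{a+1}}|^2=R^2/3+O(e^{-cN}).
\]
\end{prop}

\begin{proof}
Let $M$ be the odd one of $N$ and $N+3$, and let $v=5\la/4$. On a torus with $N$ columns and $M$ rows, give the faces of row $k$ the weight $\mathsf n(v_k)W(v_k-2\la)/b(v_k)$, where $v_k=v-ikT/M$. Let $\Xi(n)$ be the partition function with the sites $(0,0)$ and $(n,r)$ occupied. Here $r=\lfloor M/2\rfloor$, and $n$ takes three consecutive values near $N/2$.

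The row transfer matrices are homogeneous, with eigenvalues $f(v_k)$. By Proposition~\ref{p-gap}, \eqref{tail} and \eqref{shift},
\[
 \Xi(n)=e^{i\alpha}\sum_{a,b}|\bra{t_a}\sigma_0\ket{t_b}|^2\,\omega^{(b-a)(n+r)}+O(e^{-cN}),
\]
with $\alpha$ real and independent of $n$. Since $W(abcd)=W(adcb)$, the column transfer matrix is $\hat t(v)/B(v)$ for the chain of Proposition~\ref{p-eq}. So the same formula holds with the matrix elements of that chain. It remains to compare the moduli of the coefficients of $\omega^n$.
\end{proof}

\section{Sublattice order of the hard hexagon model}\label{s5}

We now set $\xi=0$ and work with $\cT$. We label the leading states so that $t_0$ is the Perron--Frobenius state, with positive eigenvector $\psi_0$.

\begin{prop}\label{p-free}
For every $z>0$, the partition function per site is \eqref{kappa}.
\end{prop}

\begin{proof}
For $z\ne z_c$ and $3\mid N$, the largest eigenvalue of $\cT$ is $\kappa^N(1+O(e^{-cN}))$, by \eqref{Tf} and Proposition~\ref{p-gap}. The free energy does not depend on the boundary conditions. It is convex in $\log z$, so the formula extends to $z_c$ by continuity.
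\end{proof}

By convexity, $\rho_N=\bra{t_0}\sigma_0\ket{t_0}$ tends to $\rho=z\,\partial_z\log\kappa$ for $z\ne z_c$. Let $\langle\cdot\rangle_N$ be the hard hexagon measure on the $N\times N$ torus, and let $|j|$ be the distance from $0$ to $j$ on the torus.

\begin{prop}\label{p-main}
If $z<z_c$, then $\langle\sigma_0\sigma_j\rangle_N=\rho_N^2+O(e^{-c|j|})$. If $z>z_c$ and $3\mid N$, then
\begin{equation}\label{lro}
 \langle\sigma_0\sigma_j\rangle_N=\rho_N^2+\frac{2R^2}9\cos\frac{2\pi(j_1+j_2)}3+O(e^{-c|j|}).
\end{equation}
Moreover, for $z>z_c$ and each sublattice, there is a Gibbs measure in which sites are occupied with probability $\rho+2R/3$ on that sublattice and $\rho-R/3$ elsewhere.
\end{prop}

\begin{proof}
By symmetry we may take $j=(n,r)$ with $|n|\le r\le N/2$. Then
\[
 \langle\sigma_0\sigma_j\rangle_N=\tr(\sigma_0\cT^r\sigma_n\cT^{N-r})/\tr\cT^N .
\]
By \eqref{tail} and Proposition~\ref{p-gap}(ii), keeping only the level-zero states changes this by $O(e^{-cr})$. This proves the first claim. For $z>z_c$ it leaves
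\begin{equation}\label{three}
 \tfrac13\sum_{a,b}|\sigma_{ab}|^2\omega^{(b-a)(n+r)},\qquad \sigma_{ab}=\bra{t_a}\sigma_0\ket{t_b}.
\end{equation}

Write $\simeq$ for equality up to $O(e^{-cN})$, in $L^2$ for functions. The rows $X_r$ of the infinite cylinder form a Markov chain with stationary law $\psi_0^2$. Its transition operator is normal. It has eigenfunctions $1,\chi_1,\bar\chi_1$ with eigenvalues $\simeq1,\omega,\omega^2$, and the rest of its spectrum lies in a disc of radius $e^{-c}$. So any function with $F(X_1)\simeq F(X_0)$ satisfies $F\simeq\text{const}$.

We have $\chi_1(X_1)\simeq\omega\chi_1(X_0)$. Apply the last observation to $|\chi_1|$, and then to $(\chi_1/|\chi_1|)^3$. After a change of phase, $\chi_1\simeq\chi$ for a function $\chi$ with values in $\{1,\omega,\omega^2\}$. Hence $\sigma_{ab}\simeq\mathbb E[\sigma_0\chi^{b-a}]$. Thus $\sigma_{aa}\simeq\rho_N$, and $\mathsf s=\mathbb E[\sigma_0\chi]$ satisfies $|\mathsf s|\simeq R/3$ by Proposition~\ref{p-hom}. Now \eqref{three} gives \eqref{lro}.

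Condition the chain on $\chi(X_{-N})=\omega^k$. This event has probability $\simeq1/3$. For fixed $r$, it differs from $\{\chi(X_r)=\omega^{k+r}\}$ by an event of exponentially small probability. By \eqref{shift}, the conditional mean of $\sigma_{(n,r)}$ is
\[
 \simeq\rho_N+2\Re\big(\mathsf s\,\omega^{-k-n-r}\big).
\]
The conditioning recedes to infinity with $N$, so every limit point is a Gibbs measure.

It remains to find the phase of $\mathsf s$. Reflection of the ring about site $0$ transposes $\cT$, so it exchanges the states $t_1$ and $t_2$. Therefore $\sigma_{01}\sigma_{12}\sigma_{20}\simeq\mathsf s^3$ is real. This product is continuous in $z$. For large $N$ it does not vanish on a given compact subinterval of $(z_c,\infty)$. If it were negative, one sublattice would have density $\rho-2R/3$. This is impossible at large $z$, where $\rho\le1/3$ and $R\to1$. So $\mathsf s^3\simeq(R/3)^3$ for all $z>z_c$, which gives the stated densities.
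\end{proof}

Below $z_c$, no choice of boundary condition produces such an order.

\begin{prop}\label{p-dis}
Let $z<z_c$, and let $\mu$ be any Gibbs measure. Then, with $3\mid N$,
\[
 \lim_{N\to\infty}\limsup_{L\to\infty}\
 \mu\Big(\Big|\frac1{NL}\sum_{n=1}^N\sum_{r=1}^L\omega^{n+r}\sigma_{(n,r)}\Big|\Big)=0 .
\]
\end{prop}

\begin{proof}
Fix $\delta,E>0$ and a real $\alpha$, and put $O=\sum_n\cos(2\pi n/3+\alpha)\sigma_n$. Let $\|t\|_*\ge e^{-E/T}$. By \eqref{level} and \eqref{mean}, $|f(v)|\ge c_E>0$ at some point with $\Re v=5\la/4$. For $F=\hat t(v)/B(v)$, even $K$ and $0<h<1$,
\[
 c_E^K\bra te^{hO}\ket t\le\tr\big(e^{hO}(FF^*)^{K/2}\big).
\]
Since $p<0$, we have $-\bar v\equiv v+iT$ modulo $\Gamma$, and $|b(v+iT)|=|b(v)|$. Read by columns, the trace is therefore $|\tr\prod_ne^{h_n\sigma_0}\mathcal C|$, where $h_n=h\cos(2\pi n/3+\alpha)$ and $\mathcal C$ is the matrix $\hat t(v)/B(v)$ of a $K$-site chain with imaginary inhomogeneities.

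As $\sum h_n=0$, we may subtract from $\sigma_0$ its mean $\rho'$ in the leading state of $\mathcal C$. Proposition~\ref{p-gap} and second-order perturbation theory give
\[
 \big\||\mathcal C|^{1/2}e^{h_n(\sigma_0-\rho')}|\mathcal C|^{1/2}\big\|\le e^{C(\eps_K+h^2)} .
\]
Since $\mathcal C$ is normal, the trace is at most $2^Ke^{CN(\eps_K+h^2)}$. Choose $h$ small, and then $K$ large. Then $\bra t1_{O>\delta N}\ket t$ is exponentially small in $N$. By Proposition~\ref{p-gap}(iii), for large $N$,
\[
 \|1_{O>\delta N}\cT\|\le2e^{-E/T}\kappa^N .
\]

Call row $r$ bad if $O>\delta N$ in it, with $\alpha$ replaced by $\alpha+2\pi r/3$. Embed a box of $N-1$ columns and $L$ rows in the cylinder. The configurations with at least $\delta L$ bad rows have total weight at most $C^{N+L}e^{-E(\delta L-1)/T}\kappa^{NL}$. By subadditivity, the partition function of the box is at least $\kappa^{(N-3)(L-2)}$ for every boundary condition. For large $E$, the $\mu$-probability of $\delta L$ bad rows therefore tends to zero as $L\to\infty$. Taking $\alpha\in\frac\pi2\Z$ and letting $\delta\to0$ ends the proof.
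\end{proof}

\begin{rem}
Near $z_c$ we have $p\sim(z-z_c)/(5\sqrt5z_c)$. By \eqref{kappa}, the leading singular term of $\log\kappa$ is $3|p|^{5/3}$. The modular transformation of \eqref{R} gives $R\sim(3/\sqrt5)\,p^{1/9}$. So Baxter's exponents $\alpha=1/3$ and $\beta=1/9$ follow. At $z=1$, Proposition~\ref{p-free} gives the hard hexagon entropy constant $\kappa=1.39548\ldots$ We have not classified all Gibbs measures, and at $z=z_c$ we have determined only the free energy.
\end{rem}

\appendix

\section{Theta functions and Green functions}

Let $J(y;q)=\sum_{n\in\Z}(-1)^nq^{n(n-1)/2}y^n=J(q/y;q)$. For $p>0$, Jacobi's imaginary transformation reads
\begin{equation}\label{jac}
 \theta(u)=C_T\,e^{-(u-\pi/2)^2/T}J(e^{-2\pi u/T};x^5),\qquad x=e^{-2\pi\la/T}.
\end{equation}
For $p<0$, one applies it separately to the even and the odd factors of \eqref{z}. As $T\to0$, this gives
\begin{equation}\label{trop}
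 T\log\frac{\theta(u)}{\theta'(0)}\to
 \begin{cases}u(\pi-u),&p>0,\quad 0<u<\pi,\\ u(\pi/2-u),&p<0,\quad 0<u<\pi/2.\end{cases}
\end{equation}
The convergence holds in a complex neighbourhood of each such $u$, so it may be differentiated. Other arguments are reached by $\theta(\pi-u)=\theta(u)=-\theta(-u)$.

Let $d\le d'$ be the real parts of $v$ and $a$, in some order. Then
\begin{equation}\label{mean}
 \int_0^{2T}G_T(v+iy,a)\,dy=\int_{\mathbb R}G(v+iy,a)\,dy=\frac{20}3\Big(d-\frac\la2\Big)(2\la-d').
\end{equation}
Suppose that $d,d'$ stay in a compact subinterval of $(\la/2,2\la)$ and that $T\le T_0$. Comparing the sum defining $G_T$ with this integral gives
\begin{equation}\label{green}
 G_T(v,a)\ge c/T,\qquad\text{and}\qquad G_T(v,a)\le C_\delta/T\quad\text{if }d'-d\ge\delta .
\end{equation}
The same comparison and \eqref{trop} give, as $T\to0$,
\begin{equation}\label{zk}
 (T\log z,\ T\log\kappa)\to
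 \begin{cases}(10\la^2,\ 10\la^2/3),&p>0,\\ (-5\la^2/2,\ 0),&p<0.\end{cases}
\end{equation}

\section{Passing to the restricted model}\label{aB}

Some of the weights \eqref{sos} have poles at $\eta=\la$, so identities cannot simply be evaluated there.

\begin{prop}\label{p-res}
Consider a non-commutative polynomial in $V(\xi_1),\dots,V(\xi_M)$ and $\cos H_0$, with coefficients smooth in $\eta$. If it vanishes in the SOS model for all $\eta\ne\la$ near $\la$, then it vanishes in the restricted model at $\eta=\la$.
\end{prop}

\begin{proof}
Let $U$ be the shift of paths by one site. Let $Y_j(u)$ be the face operator that changes $H_j$ to $H_j'$ with the weight \eqref{sos} of $(H_{j-1},H_j,H_{j+1},H_j')$. Then $V(\xi_k)$ is a product of $U$ and $M-1$ face operators.

Attach to a path the point $\mathbf c\in(\mathbb R/\pi\Z)^M$ with coordinates $c_j=(j\eta+e_jH_{j-1})/2$. Let $\mathcal M$ be the set of $\eta$-dependent functions on paths of the form $F(\mathbf c,\eta)$, with $F$ smooth. We claim that all our operators preserve $\mathcal M$. First, $\cos H_{j-1}=\cos(2c_j-j\eta)$. Next, $U$ acts by
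\[
 \mathbf c\mapsto\big(c_2-\tfrac\eta2,\dots,c_M-\tfrac\eta2,\ c_1+\tfrac{(M-1)\eta+\pi}2\big).
\]
Finally, $\delta=c_1-c_2$ equals $-\eta$ if $e_1=e_2$, and $e_1H_0$ otherwise. In the second case, changing $H_1$ exchanges $c_1$ and $c_2$. So $Y_1$ acts as an operator of Shibukawa--Ueno type \cite{SU}:
\[
 Y_1(u)F=\frac{\theta(\delta+u)}{\theta(\delta)}F(c_1,c_2,\dots)
 -\frac{\theta(u)\theta(\delta+\eta)}{\theta(\eta)\theta(\delta)}F(c_2,c_1,\dots).
\]
The poles at $\delta=0$ cancel. The other $Y_j$ are conjugate to $Y_1$ by powers of $U$, which proves the claim.

Call a path good if at $\eta=\la$ it stays in $[0,\pi]$ and meets $\{0,\pi\}$ at no more than one site modulo $M$. Let $H$ be good, and let $H'$ have the same point $\mathbf c$ at $\eta=\la$. Then $\cos H'_j=\cos H_j$ for all $j$. Choose $M$ consecutive steps whose interior sites avoid $\{0,\pi\}$. On this stretch $H'=\pm H+2\pi k$, with a fixed sign and a fixed $k\in\Z$. Antiperiodicity gives $\pm\pi+4\pi k=\pi$, so $H'=H$. Using a bump function, we see that the indicator $1_H$ of a good path belongs to $\mathcal M$.

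Let $H$ be restricted. Then $Y_j1_H$ is a combination, with smooth coefficients, of $1_H$ and at most one other indicator $1_{H'}$. The path $H'$ is good. If it is not restricted, its coefficient contains the factor $\theta(H'_j)$, which vanishes at $\eta=\la$. So, modulo $(\eta-\la)\mathcal M$, every generator acts on the indicators of restricted paths as it does in the restricted model. By the claim, the same is true of every polynomial in the generators. Letting $\eta\to\la$ proves the proposition.
\end{proof}

\end{document}
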